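\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pps}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mbA}{\mathbf{A}}
\newcommand{\mbU}{\mathbf{U}}
\newcommand{\Bzero}{\mathbf{B}_2^{\circ}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mfX}{\mathfrak{X}}
\newcommand{\OS}{\mathcal{O}_S}
\newcommand{\Fn}[1]{\mathrm{F}_{#1}}
\newcommand{\FPn}[1]{\mathrm{FP}_{#1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Ner}{Ner}

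\title[Finiteness lengths of Abels' groups and Borel subgroups]{The finiteness lengths of Abels' groups and Borel subgroups over commutative rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a commutative unital ring and let $\Bzero(R)$ be the upper triangular subgroup of $\SL_2(R)$. If $R$ is not finitely generated as a $\Z$-module, we prove that Abels' group $\mbA_n(R)\leq\GL_n(R)$ has finiteness length $\min\{n-2,\phi(\Bzero(R))\}$. This was conjectured by Santos Rego. We also show that, over every $R$, the Borel subgroup of any non-commutative split reductive group has the same finiteness length as $\Bzero(R)$. Both results rest on a proof of the Bieri--Groves $\FPn{m}$-conjecture for split metabelian groups.
\end{abstract}

\maketitle

\section{Introduction}

A group $G$ is of type $\Fn{m}$ if it has a classifying space with finitely many cells in dimensions at most $m$. The supremum of such $m$ is the \emph{finiteness length} $\phi(G)$. Thus $\phi(G)\geq1$ expresses finite generation and $\phi(G)\geq2$ finite presentability.

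In all that follows, $R$ is a non-zero commutative ring with unity. We compare two families of soluble matrix groups with
\[
\Bzero(R)=\left(\begin{smallmatrix}*&*\\0&*\end{smallmatrix}\right)\leq\SL_2(R).
\]
The first family consists of \emph{Abels' groups} $\mbA_n(R)$, $n\geq2$, formed by the upper triangular matrices in $\GL_n(R)$ whose first and last diagonal entries are $1$. The second consists of the Borel subgroups of split reductive groups.

Santos Rego \cite{SR} showed that $\phi(\Bzero(R))$ is an upper bound for the finiteness lengths of many soluble linear groups. He also decided when $\mbA_n(R)$ is finitely presented, a result found earlier by Strebel in unpublished notes, and he conjectured the exact value of $\phi(\mbA_n(R))$ \cite[Conjecture~1.7]{SR}. We prove this conjecture, and we show that his bound is always attained by Borel subgroups.

\begin{thm}\label{thm:abels}
If $R$ is not finitely generated as a $\Z$-module, then
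\[
\phi(\mbA_n(R))=\min\{n-2,\ \phi(\Bzero(R))\}\qquad\text{for all }n\geq2.
\]
\end{thm}

\begin{thm}\label{thm:borel}
Let $\mcB$ be the standard Borel subgroup of a split reductive $\Z$-group scheme that is not a torus, such as $\GL_n$ with $n\geq2$ or a Chevalley--Demazure group of any type. Then $\phi(\mcB(R))=\phi(\Bzero(R))$ for every $R$.
\end{thm}

For the rings excluded in Theorem~\ref{thm:abels} one has $\phi(\mbA_n(R))=\infty$ by \cite[Theorem~1.2]{SR}.

Sections~\ref{sec:introabels} and~\ref{sec:introborel} discuss earlier work and examples. The latter also states our main tool, Theorem~\ref{thm:BG}, which concerns metabelian groups. After the preliminaries of Section~\ref{sec:prelim}, we prove Theorems~\ref{thm:BG} and~\ref{thm:borel} in Section~\ref{sec:tame} and Theorem~\ref{thm:abels} in Section~\ref{sec:abels}.

\subsection{Theorem~\ref{thm:abels} -- earlier work and examples}\label{sec:introabels}

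Abels \cite{Abels} proved that $\mbA_4(\Z[1/p])$ is finitely presented, although its center is not finitely generated. The equality $\phi(\mbA_n(\Z[1/p]))=n-2$ combines an upper bound of Bieri \cite{BieriCentre} with a lower bound of Abels and Brown \cite{AbelsBrown}. By Tiemeyer's local-global principle \cite{Tiemeyer} it extends to rings of $S$-integers in number fields; see \cite[Section~4.3]{SR}. More recently, Schesler \cite{Schesler} treated arbitrary groups between the unitriangular and the triangular subgroup of $\SL_n(\Z[1/N])$, provided the primes dividing $N$ are large.

The higher-dimensional lower bounds above come from Bruhat--Tits buildings, which a general ring does not provide. For general $R$ and $n\geq4$, the best previous result is \cite[Theorem~1.2]{SR}:
\[
\min\{2,\phi(\Bzero(R))\}\leq\phi(\mbA_n(R))\leq\phi(\Bzero(R)).
\]
To our knowledge, Theorem~\ref{thm:abels} was known only for $n\leq3$, for $\phi(\Bzero(R))\leq2$, and for $S$-integers in number fields.

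\begin{exm}
If $\OS$ is a ring of $S$-integers in a global function field, then $\phi(\Bzero(\OS))=|S|-1$ by Bux \cite{Bux}. Hence
\[
\phi(\mbA_n(\OS))=\min\{n-2,\ |S|-1\}.
\]
The case $|S|\leq3$ is in \cite[Section~4.3]{SR}. Likewise, the rings
\[
R_\ell=\Z[x,x^{-1},(1+x)^{-1},\dots,(\ell+x)^{-1},1/\ell!]
\]
of Kropholler and Mullaney \cite{KM} have $\phi(\Bzero(R_\ell))=\ell+1$ (see \cite[Example~1.6]{SR}), so $\phi(\mbA_n(R_\ell))=\min\{n-2,\ell+1\}$.
\end{exm}

\subsection{Theorem~\ref{thm:borel} -- Borel subgroups and metabelian groups}\label{sec:introborel}

For $\GL_n$ and universal Chevalley--Demazure groups, the inequality $\phi(\mcB(R))\leq\phi(\Bzero(R))$ follows from \cite[Theorem~1.1]{SR}. Equality was known for rings of $S$-integers \cite{Bux,Tiemeyer}.

Both of our theorems require us to pass finiteness properties from $R\rtimes R^\times$ to $R^k\rtimes R^\times$. This leads to the \emph{$\FPn{m}$-conjecture} of Bieri and Groves \cite{BG82}. It predicts that a finitely generated extension of an abelian group $Q$ by a $\Z Q$-module $M$ is of type $\FPn{m}$ if and only if $M$ is \emph{$m$-tame}, a condition on the Bieri--Strebel invariant of $M$ recalled in Section~\ref{sec:prelim}. The conjecture holds for $m=2$ \cite{BS}, for groups of finite Pr\"ufer rank \cite{Aberg}, for modules of finite exponent and Krull dimension one \cite{Koch}, and for split extensions when $m=3$ \cite{BH}. For split extensions, the necessity of tameness is due to Noskov \cite{Noskov} in the torsion-free case and to Kochloukova \cite{Koch} in general. We prove its sufficiency and obtain the following.

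\begin{thm}\label{thm:BG}
Let $Q$ be a finitely generated abelian group, $M$ a $\Z Q$-module, and $m\geq1$. Then
\[
M\rtimes Q\text{ is of type }\Fn{m}\iff M\rtimes Q\text{ is of type }\FPn{m}\iff M\text{ is $m$-tame}.
\]
\end{thm}

We make no claim about non-split extensions.

Theorem~\ref{thm:BG} also evaluates the term $\phi(\Bzero(R))$ in our formulas. Suppose that $R^\times$ is finitely generated and generates $R$ as a ring. By \cite[Theorem~8.1]{BG84}, the complement of the Bieri--Strebel invariant of $R$ consists of the classes of non-zero characters of $R^\times$ induced by valuations $R\to\R\cup\{\infty\}$. Therefore $\phi(\Bzero(R))+1$ is the least positive number of valuations, each non-zero on $R^\times$, whose sum vanishes on $R^\times$. If there is no such collection, then $\phi(\Bzero(R))=\infty$.

\begin{exm}
Let $N>k\geq1$, and let $f_1,\dots,f_N$ be linear forms on $\F_q^{k+1}$, any $k+1$ of which are independent. The ring $R=\F_q[f_i/f_j]$ has Krull dimension $k$, and the characters of $R^\times$ form the space $\R^N/\R(1,\dots,1)$. Since any $k+1$ of the forms span the others, a character induced by a valuation is represented by a non-negative vector with at most $k$ non-zero entries. Weighted orders of vanishing realize all these vectors. It takes $\lceil N/k\rceil$ of them to sum to a positive multiple of $(1,\dots,1)$, whence $\phi(\mbA_n(R))=\min\{n-2,\lceil N/k\rceil-1\}$.
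\end{exm}

\section{Preliminaries and Notation}\label{sec:prelim}

We use the following standard facts; see \cite[Lemma~2.1]{SR}, \cite[Chapter~7]{Geo} and \cite{BieriBook}, and \cite[Propositions~1.1 and~3.1]{Brown} for the last one. Recall also that $\Fn{m}$ implies $\FPn{m}$, and that finitely generated nilpotent groups have $\phi=\infty$.

\begin{lem}\label{lem:phi}
Let $G$ be a group and $N$ a normal subgroup.
\begin{enumerate}
\item\label{phi1} We have $\phi(G)\geq\min\{\phi(N),\phi(G/N)\}$. If $\phi(N)=\infty$, then $\phi(G)=\phi(G/N)$.
\item\label{phi2} The properties $\Fn{m}$ and $\FPn{m}$ pass to retracts and are invariant under commensurability.
\item\label{phi3} If $G$ acts on an $(m-1)$-connected simplicial complex with finitely many orbits of simplices and with stabilizers of type $\Fn{m}$, then $G$ is of type $\Fn{m}$.
\end{enumerate}
\end{lem}

Suppose $R^\times$ is finitely generated. Let $\alpha\colon H\to R^\times$ be a homomorphism from a finitely generated abelian group whose image contains all squares. The induced map $R\rtimes_\alpha H\to R\rtimes R^\times$ has finitely generated abelian kernel and its image has finite index, so the two groups have the same finiteness length. In particular, as in \cite[Lemma~3.2]{SR},
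\begin{equation}\label{eq:aff}
\phi(\Bzero(R))=\phi(R\rtimes R^\times).
\end{equation}
If $R^\times$ is not finitely generated, both sides of \eqref{eq:aff} are $0$.

Now let $Q$ be a finitely generated abelian group and $M$ a finitely generated $\Z Q$-module. Non-zero characters $\chi\colon Q\to\R$, taken up to positive scalars, form a sphere. The \emph{Bieri--Strebel invariant} $\Sigma_M$ is the set of classes $[\chi]$ such that $M$ is finitely generated over the monoid ring $\Z\{q\mid\chi(q)\geq0\}$. By \cite[Proposition~2.1]{BS},
\begin{equation}\label{eq:centralizer}
[\chi]\in\Sigma_M\iff
\begin{array}{l}
\text{some $\lambda\in\Z Q$ acts as the identity on $M$}\\
\text{and has $\chi(q)>0$ for all $q\in\supp\lambda$.}
\end{array}
\end{equation}
Hence the complement $\Sigma^c_M$ is compact.

A module $M$ is \emph{$m$-tame} if it is finitely generated and no sum of between $1$ and $m$ characters with classes in $\Sigma_M^c$ is zero. From the definition, $\Sigma^c_{M\oplus M'}=\Sigma^c_M\cup\Sigma^c_{M'}$. So if $M$ is $m$-tame, then so is $M^k$ for all $k$. Tameness is also unaffected by passing from $Q$ to a complement of its torsion subgroup.

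\begin{thm}[Kochloukova \cite{Koch}; see also \cite{Noskov}]\label{thm:koch}
Let $Q$ be abelian, $M$ a $\Z Q$-module and $m\geq1$. If $M\rtimes Q$ is of type $\FPn{m}$, then $Q$ is finitely generated and $M$ is $m$-tame.
\end{thm}

We refer to \cite{GJ} for simplicial homotopy theory. A space has \emph{finite type} if it is weakly equivalent to a CW-complex with finitely many cells in each dimension. In the next lemma, part~\eqref{s1} follows by induction on the size of the family, using homotopy pushouts. Part~\eqref{s2} follows from the skeletal filtration of the fat realization; cf.~\cite{ERW}.

\begin{lem}\label{lem:simp}
\leavevmode
\begin{enumerate}
\item\label{s1} Let $Z$ be the union of a finite family of simplicial subsets $Z_i$ that is closed under intersections. If all $Z_i$ have finite type, so does $Z$. If $Z'\subseteq Z$ is a simplicial subset and all inclusions $Z'\cap Z_i\to Z_i$ are weak equivalences, so is $Z'\to Z$.
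\item\label{s2} If all levels of a bisimplicial set have finite type, so does its diagonal. A levelwise $m$-connected map of bisimplicial sets is $m$-connected on diagonals.
\end{enumerate}
\end{lem}

The Dold--Kan correspondence assigns to a non-negative chain complex $F$ a simplicial abelian group $A$ with $\pi_*A=H_*F$ and
\[
A_k=\bigoplus_{\sigma\colon[k]\twoheadrightarrow[l]}F_l .
\]
Write $(\sigma,x)$ for the copy of $x\in F_l$ indexed by $\sigma$. A simplicial operator sends $(\sigma,x)$ to zero or to an element of the form $(\sigma',x)$ or $(\sigma',\pm\partial x)$. For a surjection $\tau$ one has $\tau^*(\sigma,x)=(\sigma\tau,x)$.

Finally, $\Ner H$ denotes the nerve of a group $H$. The classifying space of a simplicial group $\Gamma$ is the diagonal of $k\mapsto\Ner\Gamma_k$. It is connected, and its $i$-th homotopy group is $\pi_{i-1}\Gamma$.

\section{Proofs of Theorems~\ref{thm:BG} and~\ref{thm:borel}}\label{sec:tame}

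To handle Borel subgroups of all types, we prove a statement that also covers groups of Heisenberg type. Let $M_1,M_2$ be $\Z Q$-modules and let $\beta\colon M_1\times M_1\to M_2$ be $\Z Q$-bilinear. Denote by $M_1\times_\beta M_2$ the set $M_1\times M_2$ with the following group law and $Q$-action:
\begin{equation}\label{eq:heis}
(a,c)(a',c')=(a+a',\,c+c'+\beta(a,a')),\qquad q\cdot(a,c)=(qa,\,q^2c).
\end{equation}

\begin{thm}\label{thm:heis}
If $Q$ is finitely generated abelian and $M_1\oplus M_2$ is $m$-tame, then $(M_1\times_\beta M_2)\rtimes Q$ is of type $\Fn{m}$.
\end{thm}

Theorem~\ref{thm:BG} is the case $M_2=0$ combined with Theorem~\ref{thm:koch}.

The outline is as follows. We replace the modules by simplicial modules that are free in each degree. Every basis element is given a support of bounded diameter in Euclidean space. We then filter the classifying space by the radius of the smallest ball containing the support of a simplex. As a large ball is added, those of its boundary points that lie well inside $\Sigma$ turn out to contribute nothing. By tameness, the other boundary points only contribute cells of dimension greater than $m$.

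Pushing supports into a ball with the elements $\lambda$ of \eqref{eq:centralizer} is the idea of Bieri and Strebel \cite{BS}, and the use of chain homotopies for this purpose goes back to Bieri and Renz \cite{BR}. Filtrations by smallest enclosing balls are familiar from \v{C}ech complexes; see \cite{BE}.

\subsection{Resolutions with supports}

Passing to a subgroup of finite index, assume $Q=\Z^d\subset\R^d$. If $d=0$ the group is finitely generated nilpotent, so let $d\geq1$. Put $\Lambda=\Z Q$ and write $t^q\in\Lambda$ for the element given by $q\in Q$. Using the inner product, regard $\Sigma^c=\Sigma^c_{M_1\oplus M_2}$ as a set of unit vectors in $\R^d$. By tameness and compactness there is an $\eps>0$ such that
\begin{equation}\label{eq:eps}
\text{every convex combination of at most $m$ points of $\Sigma^c$ has norm $>2\eps$.}
\end{equation}
Call a unit vector \emph{good} if no point of $\Sigma^c$ is at distance less than $\eps$ from it. The good vectors form a compact set disjoint from $\Sigma^c$. By \eqref{eq:centralizer}, there are $\delta>0$ and $\lambda_1,\dots,\lambda_s\in\Lambda$, all acting as the identity on $M_1\oplus M_2$, such that
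\begin{equation}\label{eq:delta}
\text{for each good $\xi$ there is a $j$ with $\langle q,\xi\rangle\geq2\delta$ for all $q\in\supp\lambda_j$.}
\end{equation}

A \emph{complex with supports} is a bounded non-negative chain complex $F$ of finitely generated free $\Lambda$-modules with two further pieces of data. The first is a homogeneous $\Lambda$-basis, whose translates by the $t^q$ form a $\Z$-basis of $F$; these translates are called \emph{basis elements}. The second is a finite non-empty set $P(b)\subset\frac12\Z^d$ for each basis element $b$. For $x\in F$, the \emph{support} $P(x)$ is the union of the sets $P(b)$ over the basis elements occurring in $x$. The associated simplicial module has the $\Z$-basis $(\sigma,b)$ in each degree. We put $P(\sigma,b)=P(b)$ and extend $P$ in the same way.

\begin{lem}\label{lem:res}
For $i=1,2$ there is a complex with supports $F^i$, with $H_0F^i=M_i$ and $H_kF^i=0$ for $1\leq k\leq m$, such that the following hold for all $x\in F^i$.
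\begin{enumerate}
\item[(P1)] $P(t^qx)=\frac1iq+P(x)$ for all $q\in Q$.
\item[(P2)] $P(\partial x)\subseteq P(x)$.
\item[(P3)] For each $j$ there is a $\Lambda$-linear map $h_j$ of degree one on $F^i$ with
\[
\partial h_j+h_j\partial=1-\lambda_j,\qquad P(h_jx)\subseteq P(x)\cup\bigl(P(x)+\tfrac1i\supp\lambda_j\bigr).
\]
\end{enumerate}
Moreover, if $A^i$ is the simplicial module associated to $F^i$, there is a simplicial $\Lambda$-bilinear map $\tilde\beta\colon A^1\times A^1\to A^2$ inducing $\beta$ on $\pi_0$ such that
\begin{enumerate}
\item[(P4)] $P(\tilde\beta(a,a'))$ lies in the interior of $\conv(P(a)\cup P(a'))$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal K$ be the Koszul algebra, that is, the exterior algebra over $\Lambda$ on generators $e_1,\dots,e_s$ of degree one with $\partial e_j=1-\lambda_j$. Since $1-\lambda_j$ annihilates $M_i$, we may view $M_i$ as a differential graded $\mathcal K$-module concentrated in degree zero.

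Fix $\ell\geq m$. Start with the free $\mathcal K$-module on finitely many generators of degree zero, mapping onto $M_i$. Adjoin free $\mathcal K$-generators of degree $1$ whose boundaries generate the kernel of $H_0\to M_i$. Then, for $k=1,\dots,\ell$ in turn, adjoin free generators of degree $k+1$ that kill $H_k$. As $\Lambda$ is Noetherian, finitely many generators suffice at each step. The result $F^i$ has $H_0=M_i$ and $H_k=0$ for $1\leq k\leq\ell$. Its basis elements are the $t^qe_Jy$, where $y$ is a generator and $e_J$ is the ordered product of the $e_j$ with $j\in J$.

Put $L_j=\{0\}\cup\frac1i\supp\lambda_j$. Proceeding through the generators $y$ in order of degree, choose a finite non-empty set $P(y)\subset\frac12\Z^d$ containing $P(\partial y)$, and define the Minkowski sum
\[
P(t^qe_Jy)=\tfrac1iq+\sum_{j\in J}L_j+P(y).
\]
Then (P1) is clear. Property (P2) follows from
\[
\partial(e_Jy)=\sum_{j\in J}\pm(1-\lambda_j)e_{J\setminus\{j\}}\,y\pm e_J\,\partial y,
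\]
and (P3) holds with $h_j$ the multiplication by $e_j$.

Construct $F^1$ in this way with $\ell=m$, and suppose it vanishes above degree $l$. Construct $F^2$ with $\ell=\max\{m,2l\}$. Two surjections $[k]\to[l']$ and $[k]\to[l'']$ factor through a common surjection $[k]\to[k']$ with $k'\leq l'+l''$. So every pair $(b,b')$ of basis elements of $A^1_k$ is a degeneracy of such a pair in degree at most $2l$. Consequently the normalized complex of $A^1\otimes_\Lambda A^1$ vanishes above degree $2l$. It consists of projective modules and has $H_0=M_1\otimes_\Lambda M_1$. Thus $\beta$ lifts to a chain map from this complex to $F^2$, and Dold--Kan gives $\tilde\beta$.

We claim there is a constant $\kappa$ such that, for all pairs of basis elements, each point of $P(\tilde\beta(b,b'))$ is within distance $\kappa$ of $\frac12(P(b)+P(b'))$. Degeneracies change neither set. By (P1), replacing $(b,b')$ with $(t^qb,t^{q'}b')$ translates both sets by $\frac12(q+q')$. Up to these two operations there are only finitely many pairs, which proves the claim.

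Let $L\subset\Z^d$ be the vertex set of a cube whose interior contains the closed $\kappa$-ball about $0$. For all basis elements of $F^1$, replace $P(b)$ with $P(b)+L$. This preserves (P1)--(P3). Since
\[
\tfrac12(p+p')+\conv L\subseteq\conv\bigl((p+L)\cup(p'+L)\bigr)\qquad\text{for all }p,p'\in\R^d,
\]
(P4) now holds for basis elements. It holds in general by bilinearity.
\end{proof}

\subsection{The radius filtration}

Let $\Gamma=A^1\times_{\tilde\beta}A^2$ be the simplicial group with $Q$-action defined in each degree by \eqref{eq:heis}. Its underlying simplicial set is $A^1\times A^2$. Hence $\pi_0\Gamma=M_1\times_\beta M_2$ and $\pi_k\Gamma=0$ for $1\leq k\leq m$.

Let $X$ be the classifying space of $\Gamma$. A $k$-simplex $x$ of $X$ is a $k$-tuple of elements of $A^1_k\times A^2_k$, and we let $P(x)$ be the union of the supports of all its entries. By (P1), the action of $q\in Q$ translates $P(x)$ by $q$.

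For a convex set $C\subseteq\R^d$, denote by $F^i_C$, $A^i_C$, $\Gamma_C$ and $X_C$ the sets of elements with support in $C$. By (P2), $F^i_C$ is a subcomplex of abelian groups, with associated simplicial group $A^i_C$. By (P4), $\Gamma_C$ is a simplicial subgroup of $\Gamma$, and $X_C$ is its classifying space. Note that $X_C\cap X_{C'}=X_{C\cap C'}$.

A non-empty compact set $P\subset\R^d$ lies in a unique smallest closed ball, whose radius we call the \emph{radius} of $P$. The empty set is given radius $0$. A closed ball $B\supseteq P$ of positive radius is the smallest one if and only if its center lies in $\conv(P\cap\partial B)$. Let $X_{\leq r}$ and $X_{<r}$ consist of the simplices whose supports have radius $\leq r$ and $<r$, respectively. These are $Q$-invariant simplicial subsets of $X$. We write $Z_{hQ}$ for the Borel construction on a $Q$-space $Z$.

\begin{lem}\label{lem:fintype}
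For every $r\geq0$, the space $(X_{\leq r})_{hQ}$ has finite type.
\end{lem}

\begin{proof}
Let $\mathcal C$ be the set of polytopes of radius at most $r$ with vertices in $\frac12\Z^d$, including the empty one. The spaces $X_C$ with $C\in\mathcal C$ cover $X_{\leq r}$. They form a family closed under intersections, since $X_C$ depends only on $C\cap\frac12\Z^d$.

In each degree, only finitely many basis elements have support in a given $C\in\mathcal C$. So $\Gamma_C$ is finitely generated nilpotent in each degree, and $X_C$ has finite type by Lemma~\ref{lem:simp}\eqref{s2}. By Lemma~\ref{lem:simp}\eqref{s1}, for $C\neq\varnothing$ the union $\partial X_C$ of the $X_{C'}$ with $C'\subsetneq C$, $C'\in\mathcal C$, has finite type as well.

We can build $X_{\leq r}$ from the point $X_\varnothing$ by attaching each $X_C$ along $\partial X_C$, in order of increasing $|C\cap\frac12\Z^d|$. The group $Q$ permutes the non-empty members of $\mathcal C$ freely, with finitely many orbits. Hence $(X_{\leq r})_{hQ}$ arises from the torus $(X_\varnothing)_{hQ}$ by finitely many homotopy pushouts along inclusions $\partial X_C\to X_C$. It therefore has finite type.
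\end{proof}

\begin{pps}\label{pps:morse}
For all sufficiently large $r$, the pair $(X,X_{\leq r})$ is $m$-connected.
\end{pps}

\begin{proof}
Choose $D$ bounding the diameters of all the $P(b)$ and the norms of all points of the sets $\supp\lambda_j$. The radii of finite subsets of $\frac12\Z^d$ take only finitely many values below any given bound. So it suffices to show that $(X_{\leq r},X_{<r})$ is $m$-connected whenever
\[
r>\max\{3D^2/(2\delta),\ D/\eps\}.
\]
By uniqueness of the smallest ball, each simplex of $X_{\leq r}$ outside $X_{<r}$ lies in $X_B$ for exactly one closed ball $B$ of radius $r$. We are thus reduced to showing that $(X_B,X_B\cap X_{<r})$ is $m$-connected for each such $B$.

Let $o$ be the center of $B$, let $B^\circ$ be its interior, and put $S=\partial B\cap\frac12\Z^d$. For $T\subseteq S$, the set $[T]=B^\circ\cup T$ is convex. Call $T$ \emph{thin} if $o\notin\conv T$. Subsets of thin sets are thin, and
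\[
X_B=X_{[S]},\qquad X_B\cap X_{<r}=\bigcup_{T\subseteq S\text{ thin}}X_{[T]}.
\]
For $p\in S$, let $\xi_p=(o-p)/r$ be the inward unit normal. Let $S'$ be the set of those $p\in S$ for which $\xi_p$ is not good.

\medskip\noindent\emph{Step 1. If $T\subseteq S$ and $p\in T\setminus S'$, then $X_{[T\setminus\{p\}]}\to X_{[T]}$ is a weak equivalence.}

As a simplicial set, $\Gamma_C$ is $A^1_C\times A^2_C$. So it is enough to show that the complex $\bar F=F^i_{[T]}/F^i_{[T\setminus\{p\}]}$ is acyclic for $i=1,2$. A basis of $\bar F$ is given by the basis elements $b$ with $p\in P(b)\subseteq[T]$.

Choose $j$ for $\xi_p$ as in \eqref{eq:delta}. Let $b$ be such a basis element, $y\in P(b)$ and $q\in\frac1i\supp\lambda_j$. Then $y-o=(y-p)-r\xi_p$ with $|y-p|\leq D$, and $\langle q,\xi_p\rangle\geq\delta$. Therefore
\[
|y+q-o|^2=|y-o|^2+2\langle q,y-o\rangle+|q|^2\leq r^2-2r\delta+3D^2<r^2,
\]
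which means that
\begin{equation}\label{eq:inside}
P(b)+\tfrac1i\supp\lambda_j\subseteq B^\circ.
\end{equation}
By (P3) and \eqref{eq:inside}, $h_jb$ lies in $F^i_{[T]}$. Define $h\colon\bar F\to\bar F$ on the basis by letting $h(b)$ be the class of $h_jb$.

Suppose a basis element $b'$ occurs in $\partial b$ and $p\notin P(b')$. Then $P(b')\subseteq P(b)\setminus\{p\}$ by (P2), so $h_jb'$ lies in $F^i_{[T\setminus\{p\}]}$ by (P3) and \eqref{eq:inside}. It follows that $h(\partial b)$ is the class of $h_j\partial b$. Hence $(\partial h+h\partial)(b)$ is the class of $b-\lambda_jb$. By (P1) and \eqref{eq:inside}, $\lambda_jb$ has support in $B^\circ$ and so vanishes in $\bar F$. Thus $h$ contracts $\bar F$, which completes Step~1.

\medskip
Repeating Step~1, we see that $X_{[T\cap S']}=X_{[S']}\cap X_{[T]}$ includes into $X_{[T]}$ by a weak equivalence, for every $T\subseteq S$. By Lemma~\ref{lem:simp}\eqref{s1}, the pair $(X_B,X_B\cap X_{<r})$ is weakly equivalent to
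\begin{equation}\label{eq:pair}
\Bigl(X_{[S']},\ \bigcup_{T\subseteq S'\text{ thin}}X_{[T]}\Bigr).
\end{equation}

\noindent\emph{Step 2. The pair \eqref{eq:pair} is $m$-connected.}

By Lemma~\ref{lem:simp}\eqref{s2} we may work in a fixed degree $k$ of $\Gamma$. Let $I$ be the finite set of basis elements of $A^1_k\oplus A^2_k$ whose support lies in $[S']$ and meets $S'$. For $T\subseteq S'$, let $I_T\subseteq I$ consist of those with support in $[T]$. Reading off the coefficients of the elements of $I$ gives a surjection $(\Gamma_{[S']})_k\to\Z^I$. It is a homomorphism, because by (P4) the relevant values of $\tilde\beta$ have support in $B^\circ$. The preimage of $\Z^{I_T}$ is $(\Gamma_{[T]})_k$.

A surjection of groups induces a Kan fibration of nerves. So the $k$-th level of \eqref{eq:pair} is the preimage, under a fibration, of the pair
\[
\Bigl(\Ner\Z^I,\ \bigcup_{T\subseteq S'\text{ thin}}\Ner\Z^{I_T}\Bigr),
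\]
and it suffices to show that this pair is $m$-connected. By Lemma~\ref{lem:simp}\eqref{s1} we may replace each factor $\Ner\Z$ with the circle it contains. We obtain the torus $(\mathbb S^1)^I$ and the union of its coordinate subtori $(\mathbb S^1)^{I_T}$ with $T$ thin. We show that this union contains the $m$-skeleton of the product cell structure.

Let $b_1,\dots,b_l\in I$ with $l\leq m$, and put $T=S'\cap(P(b_1)\cup\dots\cup P(b_l))$. For each $\nu$ choose a point $p_\nu\in P(b_\nu)\cap S'$ and a vector $\zeta_\nu\in\Sigma^c$ with $|\xi_{p_\nu}-\zeta_\nu|<\eps$. Since $D/r<\eps$, every $p\in P(b_\nu)\cap S'$ satisfies $|\xi_p-\zeta_\nu|<2\eps$. So each convex combination of the $\xi_p$ with $p\in T$ is within $2\eps$ of a convex combination of $\zeta_1,\dots,\zeta_l$. By \eqref{eq:eps} it is non-zero. Thus $T$ is thin, and $b_1,\dots,b_l\in I_T$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:heis}]
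Put $G=(M_1\times_\beta M_2)\rtimes Q$. The space $X_{hQ}$ has fundamental group $G$, and its homotopy groups vanish in degrees $2,\dots,m+1$. By Proposition~\ref{pps:morse}, for large $r$ the composite
\[
(X_{\leq r})_{hQ}\to X_{hQ}\to K(G,1)
\]
is $m$-connected. By Lemma~\ref{lem:fintype} its source has finite type. So a $K(G,1)$ can be obtained from a complex with finite $m$-skeleton by attaching cells of dimension greater than $m$.
\end{proof}

\subsection{Borel subgroups}

\begin{proof}[Proof of Theorem~\ref{thm:borel}]
Let $\Phi\neq\varnothing$ be the root system, with root subgroups $\mfX_\alpha=\{x_\alpha(r)\mid r\in R\}$. Put $Q=R^\times$, and let $H$ be the group of $R$-points of the split maximal torus; it is a non-trivial direct power of $Q$. Then $\mcB(R)=U\rtimes H$, where $U$ is the product of the $\mfX_\alpha$ with $\alpha>0$. If $Q$ is not finitely generated, both finiteness lengths are $0$. So assume that it is.

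For a simple root $\alpha$, the group $\mcB(R)$ retracts onto $\mfX_\alpha\rtimes H$. Since $\alpha(\alpha^\vee(q))=q^2$, the argument for \eqref{eq:aff} gives $\phi(\mcB(R))\leq\phi(\Bzero(R))$. This is the bound of \cite[Theorem~1.1]{SR}.

Conversely, let $1\leq m\leq\phi(\Bzero(R))$ be an integer. By \eqref{eq:aff} and Theorem~\ref{thm:koch}, $R$ is an $m$-tame $\Z Q$-module. Let $\Psi$ be the intersection of $\Phi$ with a linear subspace, and let $U_\Psi$ be generated by the $\mfX_\alpha$ with $\alpha\in\Psi$ positive. We show by induction on $|\Psi|$ that $U_\Psi\rtimes H$ is of type $\Fn{m}$. This is clear for $\Psi=\varnothing$.

Otherwise let $\gamma$ be the highest root of an irreducible component of $\Psi$. Every positive root $\alpha\neq\gamma$ of $\Psi$ has $\langle\alpha,\gamma^\vee\rangle\in\{0,1\}$; see \cite[VI, \S1.8, Proposition~25]{Bourbaki}. Let $\alpha_1,\dots,\alpha_k$ be those with value $1$, and put $\Psi'=\Psi\cap\gamma^\perp$. By Chevalley's commutator formula, $U_\Psi=N\rtimes U_{\Psi'}$, where $N$ consists of the unique products
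\[
x_{\alpha_1}(a_1)\cdots x_{\alpha_k}(a_k)\,x_\gamma(c),\qquad (a,c)\in R^k\times R.
\]
The same formula shows that $\mfX_\gamma$ is central in $N$ and that $[x_{\alpha_i}(r),x_{\alpha_j}(r')]=x_\gamma(n_{ij}rr')$ for certain integers $n_{ij}$. Thus $N=R^k\times_\beta R$ with $\beta(a,a')=\sum_{i>j}n_{ij}a_ia'_j$, and $\gamma^\vee(q)$ acts on $N$ as in \eqref{eq:heis}.

By Theorem~\ref{thm:heis}, $N\rtimes Q$ is of type $\Fn{m}$. So is its quotient $N\rtimes\gamma^\vee(Q)$, by Lemma~\ref{lem:phi}\eqref{phi1}. The finitely generated group $\gamma^\vee(Q)$ is central in $U_{\Psi'}\rtimes H$, and there is a short exact sequence
\[
N\rtimes\gamma^\vee(Q)\hookrightarrow U_\Psi\rtimes H\twoheadrightarrow(U_{\Psi'}\rtimes H)/\gamma^\vee(Q).
\]
The induction hypothesis and Lemma~\ref{lem:phi}\eqref{phi1} finish the proof.
\end{proof}

\section{The Finiteness Lengths of Abels' Groups}\label{sec:abels}

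Following Strebel (see \cite[Section~1.2]{SR}), we allow the diagonal entries to range over any subgroup $Q\leq R^\times$. Let $\mbU_n(R)$ be the upper unitriangular group, and put
\[
G=\mbA_n(R,Q)=\mbU_n(R)\rtimes\{\Diag(1,t_2,\dots,t_{n-1},1)\mid t_i\in Q\}.
\]

\begin{thm}\label{thm:general}
Suppose $R$ is not finitely generated as a $\Z$-module, and let $n\geq2$ and $m\geq1$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\mbA_n(R,Q)$ is of type $\Fn{m}$.
\item[(b)] $\mbA_n(R,Q)$ is of type $\FPn{m}$.
\item[(c)] $m\leq n-2$, the group $Q$ is finitely generated, and $R$ is an $m$-tame $\Z Q$-module.
\end{enumerate}
\end{thm}

We let $G$ act on a complex $Y$ of dimension $n-2$. Theorem~\ref{thm:BG} controls the stabilizers. We show that $Y$ is $(n-3)$-connected over every ring, which gives the lower bound. The upper bound comes from the top homology of $Y$, which is not finitely generated over $\Z G$.

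\subsection{A space for $\mbA_n(R)$}

Let $e_1,\dots,e_a$ be the standard basis of $R^a$. For $S\subseteq\{1,\dots,a\}$, let $R^S$ be the span of the $e_j$ with $j\in S$. Call a vector \emph{$j$-monic} if its $j$-th coordinate is $1$ and all later coordinates vanish. A \emph{Schubert submodule of type $S$} is a submodule of the form $uR^S$ with $u\in\mbU_a(R)$. Equivalently, it is spanned by one $j$-monic vector for each $j\in S$.

\begin{lem}\label{lem:chains}
A Schubert submodule determines its type. Every chain of Schubert submodules is of the form $uR^{S_0}\subset\dots\subset uR^{S_k}$ for a single $u\in\mbU_a(R)$.
\end{lem}

\begin{proof}
Let $W$ be spanned by $j$-monic vectors $v_j$, $j\in S$. The last non-zero coordinate of a non-zero vector $\sum c_jv_j$ sits at the largest $j$ with $c_j\neq0$. So $W$ contains a $j$-monic vector exactly when $j\in S$. Moreover, any choice of $j$-monic vectors in $W$, one for each $j\in S$, differs from the $v_j$ by a unitriangular matrix and hence spans $W$.

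Given a chain, take as the $j$-th column of $u$ a $j$-monic vector from the smallest member containing one, or $e_j$ if no member does.
\end{proof}

From now on let $n\geq3$. Let $\Delta(R)$ be the order complex of the poset of non-zero proper Schubert submodules of $R^n$. Let $Y\subseteq\Delta(R)$ be the full subcomplex on the vertices whose type $S$ satisfies
\[
n\in S\quad\text{and}\quad1\notin S.
\]
All invertible upper triangular matrices act on both complexes and preserve types. By Lemma~\ref{lem:chains}, both complexes have dimension $n-2$, and $G$ has finitely many orbits of simplices in $Y$.

\begin{pps}\label{pps:stab}
If $Q$ is finitely generated and $R$ is an $m$-tame $\Z Q$-module, then the stabilizer in $G$ of every simplex of $Y$ is of type $\Fn{m}$.
\end{pps}

\begin{proof}
By Lemma~\ref{lem:chains}, we may assume that the simplex is $R^{S_0}\subset\dots\subset R^{S_k}$. Write $i\prec j$ if $i<j$ and every $S_l$ containing $j$ also contains $i$. This is a partial order with $1\not\prec n$. The stabilizer consists of the matrices of $G$ whose off-diagonal entry $(i,j)$ vanishes unless $i\prec j$.

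For $\{1,n\}\subseteq I\subseteq\{1,\dots,n\}$, let $G_I$ be the group of matrices with rows and columns indexed by $I$ that satisfy these same conditions, on and off the diagonal. We show by induction on $|I|$ that $G_I$ is of type $\Fn{m}$. The group $G_{\{1,n\}}$ is trivial.

If $|I|>2$, some $j\in I\setminus\{1,n\}$ is maximal or minimal in $(I,\prec)$. Indeed, take any $i\in I\setminus\{1,n\}$, a maximal element $i^+\succeq i$ and a minimal element $i^-\preceq i$. Then $i^+\neq1$ and $i^-\neq n$. We cannot have both $i^+=n$ and $i^-=1$, since $1\not\prec n$.

For such a $j$, the $j$-th row or the $j$-th column of every matrix in $G_I$ vanishes off the diagonal. Deleting row and column $j$ is therefore a homomorphism from $G_I$ onto $G_{I\setminus\{j\}}$. Its kernel is isomorphic to $R^l\rtimes Q$ for some $l\geq0$, with $Q$ acting by scalars (after inverting $Q$ if necessary). The module $R^l$ is $m$-tame, so this kernel is of type $\Fn{m}$ by Theorem~\ref{thm:BG}. Now apply Lemma~\ref{lem:phi}\eqref{phi1}.
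\end{proof}

\begin{pps}\label{pps:conn}
For every $R$, the complex $Y$ is $(n-3)$-connected.
\end{pps}

\begin{proof}
The induction requires a larger family of posets. For $a,k\geq1$, let $\mcP(a,k)$ be the set of pairs $(W,w)$, where $W\subseteq R^a$ is a Schubert submodule, possibly zero, whose type does not contain $1$, and $w=(w_1,\dots,w_k)\in(R^a/W)^k$. Put $(W,w)\leq(W',w')$ if $W\subseteq W'$ and $w$ maps to $w'$. The assignment $(W,w)\mapsto W+R(w+e_n)$ identifies $\mcP(n-1,1)$ with the poset of vertices of $Y$.

We prove by induction on $a$, for all $k$ at once, that $\mcP(a,k)$ is $(a-2)$-connected. For $a=1$ this only says that the poset is non-empty. Let $a\geq2$ and put $\mcP=\mcP(a,k)$.

Let $\mcP^+\subseteq\mcP$ consist of the pairs whose type contains $a$. It is closed upwards, and we have an isomorphism
\[
\iota^+\colon\mcP(a-1,k+1)\to\mcP^+,\qquad(W;v,w)\mapsto(W+R(v+e_a),\,w).
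\]
Here $v\in R^{a-1}/W$ and $w\in(R^{a-1}/W)^k$, and we use the isomorphism $R^{a-1}/W\cong R^a/(W+R(v+e_a))$.

For a pair outside $\mcP^+$, the last coordinates of $w_1,\dots,w_k$ form a well-defined vector $c\in R^k$. So the complement of $\mcP^+$ is a disjoint union of mutually incomparable subposets $\mcP_c$, $c\in R^k$, with isomorphisms
\[
\iota_c\colon\mcP(a-1,k)\to\mcP_c,\qquad(W,w)\mapsto(W,w+ce_a).
\]
Here and below, $cv$ stands for $(c_1v,\dots,c_kv)$. Define
\[
f_c\colon\mcP(a-1,k+1)\to\mcP(a-1,k),\qquad(W;v,w)\mapsto(W,w+cv).
\]
Since $e_a\equiv-v$ modulo $W+R(v+e_a)$, we have
\[
\iota_c(y)\leq\iota^+(x)\iff y\leq f_c(x).
\]
Comparable maps of posets are homotopic. It follows that $Z_c=\mcP^+\cup\mcP_c$ deformation retracts onto $\mcP_c$, and that $\iota_cf_c\simeq\iota^+$ as maps into $\mcP$, for every $c$.

We claim that each $\iota_c$ is null-homotopic in $\mcP$. For $1\leq i\leq k$, let $\pi_i$ be the self-map of $\mcP(a-1,k)$ that replaces $w_i$ with $0$, and let $c'$ arise from $c$ by adding $1$ to its $i$-th entry. The order-preserving map
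\[
g\colon\mcP(a-1,k)\to\mcP(a-1,k+1),\qquad(W,w)\mapsto(W;\,-w_i,\,w+cw_i)
\]
satisfies $f_cg=\mathrm{id}$ and $f_{c'}g=\pi_i$. Hence
\[
\iota_c=\iota_cf_cg\simeq\iota^+g\simeq\iota_{c'}f_{c'}g=\iota_{c'}\pi_i.
\]
Doing this for $i=1,\dots,k$ in turn, we find $\iota_c\simeq\iota_{c''}\pi_k\cdots\pi_1$ for some $c''$. The last map factors through the poset of pairs $(W,0)$. This poset has the least element $(0,0)$ and is thus contractible, which proves the claim.

The order complex of $\mcP$ is therefore the union of those of the $Z_c$, any two of which meet in $\mcP^+$, and each inclusion $Z_c\to\mcP$ is null-homotopic. By induction, $\mcP^+$ and the $Z_c$ are $(a-3)$-connected. As $\mcP^+$ is non-empty, $\mcP$ is connected. If $a\geq3$, then $\mcP$ is simply connected by van Kampen's theorem. For $1\leq i\leq a-2$ we have $\tilde H_{i-1}(\mcP^+)=0$, so by Mayer--Vietoris $H_i(\mcP)$ is generated by the images of the $H_i(Z_c)$ and hence vanishes. The Hurewicz theorem completes the induction.
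\end{proof}

\subsection{The top homology}

\begin{pps}\label{pps:top}
If some $q\in Q$ is not integral over $\Z$, then $H_{n-2}(Y)$ is not finitely generated as a $\Z G$-module.
\end{pps}

\begin{proof}
\emph{Step 1: a valuation.} The elements $f(q)$, with $f\in\Z[x]$ monic, form a multiplicative set not containing $0$. Choosing a prime ideal disjoint from it, we get a homomorphism $\theta\colon R\to K$ to a field such that $\theta(q)$ is not integral over $\Z$. Then $\theta(q)$ is either transcendental over the prime field or an algebraic number that is not an algebraic integer. In both cases, the subfield it generates has a real valuation that is negative on $\theta(q)$. Extend it to a valuation $v\colon K\to\R\cup\{\infty\}$.

\medskip\noindent\emph{Step 2: cycles in $\Delta(K)$.} Put $U=\mbU_n(K)$. An ordering $w=(w_1,\dots,w_n)$ of $\{1,\dots,n\}$ gives a top-dimensional simplex
\[
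\sigma_w=\bigl(K^{\{w_1\}}\subset K^{\{w_1,w_2\}}\subset\cdots\bigr)
\]
of $\Delta(K)$. Its stabilizer $U_w\leq U$ consists of the matrices whose entry $(i,j)$, for $i<j$, vanishes unless $i$ precedes $j$ in $w$. In particular $U_{w_0}=1$ for $w_0=(n,\dots,1)$. Orient all simplices by inclusion. By Lemma~\ref{lem:chains}, an $(n-2)$-chain $z$ of $\Delta(K)$ is a family of elements $z_w\in\Z[U/U_w]$.

Suppose $w'$ arises from $w$ by putting two neighbors that were in decreasing order into increasing order. Then $U_w\leq U_{w'}$, and the common facet of $\sigma_w$ and $\sigma_{w'}$ has stabilizer $U_{w'}$. Its translates are facets only of translates of $\sigma_w$ and $\sigma_{w'}$. So if $z$ is a cycle, then $-z_{w'}$ is the image of $z_w$ in $\Z[U/U_{w'}]$. Every ordering can be reached from $w_0$ by such moves. Hence, for a cycle $z$ and every $w$,
\begin{equation}\label{eq:cycle}
\pm z_w\text{ is the image of }z_{w_0}\in\Z[U]\text{ in }\Z[U/U_w].
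\end{equation}

Now $\theta$ induces a type-preserving simplicial map $\Delta(R)\to\Delta(K)$, and $H_{n-2}(Y)$ is the group of $(n-2)$-cycles of $Y$. Define
\[
\rho\colon H_{n-2}(Y)\to\Z[U],\qquad\rho(z)=(\theta_*z)_{w_0}.
\]
For $u\in\mbU_n(R)$ and any diagonal $t\in\GL_n(R)$ we have
\begin{equation}\label{eq:equiv}
\rho(utz)=\theta(ut)\,\rho(z)\,\theta(t)^{-1}.
\end{equation}
For $j<n$, let $w$ be obtained from $w_0$ by moving $j$ to the front. Then $U_w$ is the group $U^{(j)}$ of matrices in $U$ that agree with the identity outside the $j$-th row. The first vertex of $\sigma_w$ has type $\{j\}$, which does not occur in $Y$. By \eqref{eq:cycle},
\begin{equation}\label{eq:rows}
\rho(z)\text{ maps to zero in }\Z[U/U^{(j)}]\text{ for all }z\in H_{n-2}(Y)\text{ and }j<n.
\end{equation}

\noindent\emph{Step 3: $\rho\neq0$.} For $\epsilon\in\{0,1\}$, put
\[
p_{n,\epsilon}=e_n+\epsilon e_1\qquad\text{and}\qquad p_{i,\epsilon}=e_n+e_i+\epsilon e_1\quad(1<i<n).
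\]
For each non-empty $I\subseteq\{2,\dots,n\}$ and each $(\epsilon_i)\in\{0,1\}^I$, consider the span of the $p_{i,\epsilon_i}$ with $i\in I$. Let $i_0=n$ if $n\in I$, and $i_0=\min I$ otherwise. The vector $p_{i_0,\epsilon_{i_0}}$ is $n$-monic, and $p_{i,\epsilon_i}-p_{i_0,\epsilon_{i_0}}$ is $i$-monic for the other $i\in I$. So this span is a vertex of $Y$.

Modulo $e_1$, the vectors $p_{2,0},\dots,p_{n,0}$ form a basis. Hence the span contains $p_{i,\epsilon}$ if and only if $i\in I$ and $\epsilon=\epsilon_i$, and the same is true over $K$. We obtain an embedding into $Y$ of the barycentrically subdivided boundary of the $(n-1)$-dimensional cross-polytope, and it remains an embedding after applying $\theta$. The fundamental cycle $z^*$ of this sphere has $\theta_*z^*\neq0$. By \eqref{eq:cycle}, $\rho(z^*)\neq0$.

\medskip\noindent\emph{Step 4: conclusion.} Suppose that $z_1,\dots,z_l$ generate $H_{n-2}(Y)$ over $\Z G$. For $C$ large enough, the subgroup
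\[
L=\{u\in U\mid v(u_{ij})\geq-C(j-i)\text{ for all }i<j\}
\]
contains the supports of all the $\rho(z_\nu)$.

Let $t=\Diag(t_1,\dots,t_n)\in G$. Since $t_1=t_n$, the maximum of the numbers $v(\theta(t_j))$ is attained at some $j<n$. For this $j$, conjugation by $\theta(t)$ maps $U^{(j)}\cap L$ into $L$. By \eqref{eq:rows}, $\rho(z_\nu)$ is an integral combination of differences $u-u'$ with $u^{-1}u'\in U^{(j)}\cap L$. So by \eqref{eq:equiv}, $\rho(gz_\nu)$ maps to zero in $\Z[U/L]$ for every $g\in G$. Thus the whole image of $\rho$ maps to zero in $\Z[U/L]$.

On the other hand, $\tau=\Diag(q^n,\dots,q^2,q)$ acts on $Y$, although it does not lie in $G$. Conjugation by $\tau$ multiplies the entry $(i,j)$ by $q^{j-i}$, and $v(\theta(q))<0$. So for any $u\neq1$ in $U$ we have $\theta(\tau)^ku\,\theta(\tau)^{-k}\notin L$ once $k$ is large. For large $k$, the elements of the support of $\rho(\tau^kz^*)$ therefore lie in distinct left cosets of $L$. Then $\rho(\tau^kz^*)$ has non-zero image in $\Z[U/L]$, a contradiction.
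\end{proof}

\subsection{Proof of Theorem~\ref{thm:abels}}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
If $n=2$, then $G\cong(R,+)$ is not finitely generated and all three statements fail. Let $n\geq3$. Statement (c) implies (a) by Propositions~\ref{pps:stab} and~\ref{pps:conn} and Lemma~\ref{lem:phi}\eqref{phi3}. Clearly (a) implies (b).

Assume (b). The lower right $2\times2$ block defines a retraction of $G$ onto $R\rtimes Q$. By Lemma~\ref{lem:phi}\eqref{phi2} and Theorem~\ref{thm:koch}, $Q$ is finitely generated and $R$ is $m$-tame. It remains to rule out $m\geq n-1$.

In that case, Proposition~\ref{pps:conn} gives an exact sequence of $\Z G$-modules
\[
0\to H_{n-2}(Y)\to C_{n-2}(Y)\to\dots\to C_0(Y)\to\Z\to0.
\]
Here $\Z$ is of type $\FPn{n-1}$ by assumption. Each $C_i(Y)$ is a finite sum of permutation modules whose stabilizers are of type $\FPn{n-1}$ by Proposition~\ref{pps:stab}, so it is of type $\FPn{n-1}$ too. The kernel of a surjection between modules of type $\FPn{k}$ is of type $\FPn{k-1}$; see \cite[Proposition~1.4]{BieriBook}. Applying this $n-1$ times shows that $H_{n-2}(Y)$ is finitely generated.

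By Proposition~\ref{pps:top}, every element of $Q$ is then integral over $\Z$. As $Q$ is finitely generated, the image of $\Z Q$ in $R$ is a finitely generated $\Z$-module. Since $R$ is finitely generated over $\Z Q$, it is finitely generated over $\Z$, contrary to our hypothesis.
\end{proof}

Theorems~\ref{thm:general} and~\ref{thm:BG} together give
\[
\phi(\mbA_n(R,Q))=\min\{n-2,\ \phi(R\rtimes Q)\}
\]
whenever $R$ is not finitely generated as a $\Z$-module. Taking $Q=R^\times$ and using \eqref{eq:aff} proves Theorem~\ref{thm:abels}.\qed

\subsubsection{Remarks on the proof of Theorem~\ref{thm:abels}}

For $n=4$, the stabilizers of the four coordinate vertices of $Y$ are the horospherical subgroups $H_1,\dots,H_4$ of \cite[Section~4.1]{SR}. In this sense our lower bound continues the approach by higher generation of Abels and Holz \cite{AH} and of Santos Rego. For larger $n$ we use $2^{n-2}$ such subgroups rather than three, and the induction in Proposition~\ref{pps:conn} takes the place of commutator calculations.

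Over a field $K$, the complex $\Delta(K)$ is the Tits building of $\GL_n(K)$, and $Y$ consists of the subspaces that miss a fixed line and are not contained in a fixed hyperplane through that line. Connectivity results for subcomplexes of this kind are known over fields; compare \cite{AbelsBrown,Schulz}. Restricting to Schubert submodules is what allows an argument over any ring. The use of a valuation to detect essential cycles in Proposition~\ref{pps:top} is in the spirit of \cite{Aberg,Bux}.

\end{document}
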